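\documentclass[10pt,leqno]{amsart}
\usepackage{amssymb}

\newcommand\R{{\mathbb R}}
\def\AA{{\mathcal A}}
\def\BB{{\mathcal B}}
\def\EE{{\mathcal E}}
\def\LL{{\mathcal L}}
\def\PP{{\mathcal P}}
\def\SS{{\mathcal S}}
\def\TT{{\mathcal T}}
\def\WW{{\mathcal W}}
\def\YY{{\mathcal Y}}
\def\ba{{\bf a}}
\def\bb{{\bf b}}
\def\bB{{\bf B}}
\def\ee{{\mathsf e}}
\def\eps{{\varepsilon}}
\def\tr{\operatorname{tr}}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}

\begin{document}

\title[Confined Vlasov-Poisson-Landau system]{The Vlasov-Poisson-Landau system \\ for a trapped plasma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study one species of charged particles with Coulomb collisions, held in $\R^3$ by an external potential and a uniform magnetic field. We prove that the thermal equilibrium, of any mass, is nonlinearly asymptotically stable. The admissible traps need no symmetry and include the Penning trap. Collisions are rare far from the centre, and the convergence is only algebraic. We compute its exponent and show that it is optimal for homogeneous axisymmetric traps. For Landau collisions with confinement, the earlier nonlinear result concerns the harmonic potential without self-consistent field.
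\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper is about the long time behaviour of the Vlasov-Poisson-Landau system
\begin{equation}\label{eq:VPL}
\partial_tF+v\cdot\nabla_xF+(v\wedge\bB-\nabla V-\nabla U_F)\cdot\nabla_vF=Q(F,F),\qquad F(0)=F_0,
\end{equation}
for a density $F=F(t,x,v)\ge0$, $x,v\in\R^3$. The self-consistent potential is
$$
U_F(x):=\frac{\ee}{4\pi}\iint\frac{F(y,v)}{|x-y|}\,dy\,dv,
$$
where the coupling constant $\ee\ge0$ is of any size. The collision operator is the Landau-Coulomb operator
$$
Q(G,F):={\rm div}_v(\ba_G\nabla_vF-\bb_GF)=\ba_G:\nabla_v^2F+8\pi GF,
$$
$$
\ba_G:=\frac1{|v|}\Bigl(I-\frac{v\otimes v}{|v|^2}\Bigr)*_vG,\qquad \bb_G:=-\frac{2v}{|v|^3}*_vG .
$$
The trap consists of a constant vector $\bB\in\R^3$ and a potential $V\in C^2(\R^3)$, $V\ge1$, such that
\begin{equation}\label{eq:H1}
\liminf_{|x|\to\infty}\frac{x\cdot\nabla V}{V}\ge\alpha>0,\qquad
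\lambda:=\limsup_{|x|\to\infty}\frac{|\bB\wedge x|}{\sqrt{2V}}<\infty .
\end{equation}
When $\ee>0$ we exclude harmonic potentials with an attractive Coulomb tail. With $\langle x\rangle:=(1+|x|^2)^{1/2}$, this means that
\begin{equation}\label{eq:H2}
\text{no polynomial $P$ of degree $\le2$ satisfies } C^{-1}\le\langle x\rangle(P-V)\le C\text{ on }\R^3 .
\end{equation}
Our rates are expressed through the number
\begin{equation}\label{eq:kappa}
\kappa:=1+\xi^2>1,\qquad\text{where $\xi>0$ solves }\ 2\xi^2+2\lambda\xi=\alpha .
\end{equation}

A first example is $V=\langle x\rangle^\alpha$ with any $\alpha>0$ and $\bB=0$, for which $\kappa=1+\alpha/2$. A second one is
\begin{equation}\label{eq:Penning}
V=1+\tfrac12\omega_\perp^2(x_1^2+x_2^2)+\tfrac12\omega_3^2x_3^2,\qquad\bB=Be_3,\qquad\omega_\perp,\omega_3>0,
\end{equation}
for which $\alpha=2$ and $\lambda=|B|/\omega_\perp$. Passing to a frame which rotates with angular velocity $\Omega e_3$ changes $(B,\omega_\perp^2)$ into $(B+2\Omega,\omega_\perp^2-\Omega(\Omega+B))$. In this way \eqref{eq:Penning} describes the Penning trap in the frame of the plasma, see \cite{DO}.

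\smallskip
A {\it thermal equilibrium} is a stationary solution of the form
\begin{equation}\label{eq:M}
M=M_0\,e^{-E},\qquad E:=\tfrac12|v|^2+\Phi(x),\qquad\Phi:=V+U_M,\qquad M_0>0 .
\end{equation}
There is one for each value of the mass \cite{Dol}, and we fix it from now on. Taking the temperature equal to $1$ is no restriction. Indeed the substitution $F=\tau\widetilde F(\tau t,x,v/\tau)$ only changes $(V,\bB,\ee)$ into $(V/\tau^2,\bB/\tau,\tau^2\ee)$.

\smallskip
We next describe the conserved quantities. The first is the energy
$$
\EE(F):=\iint F\,\bigl(\tfrac12|v|^2+V+\tfrac12U_F\bigr).
$$
For the others, let $\WW$ be the space of functions $p(x)+u(x)\cdot v$, where $p$ is a polynomial of degree $\le2$ and $u=u_0+\omega\wedge x$ is an infinitesimal rigid motion. When $\ee=0$, we add $x\cdot v$ and $E$ to the generators of $\WW$. We denote by $\SS$ the largest subspace of $\WW$ which is invariant under
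$$
\TT_0:=v\cdot\nabla_x+(v\wedge\bB-\nabla V)\cdot\nabla_v .
$$
Suppose that $\ee>0$ and that $u\cdot\nabla V$ is not a polynomial of degree $\le2$ for any rigid motion $u\ne0$. Then $\SS$ consists of the constants. For \eqref{eq:Penning}, $\SS$ also contains the coordinates $x_i,v_i$ and the canonical angular momentum
$$
J:=x_1v_2-x_2v_1+\tfrac12B(x_1^2+x_2^2).
$$
The datum $F_0$ has the same invariants as $M$ when
\begin{equation}\label{eq:constraints}
\EE(F_0)=\EE(M),\qquad\iint(F_0-M)\,\zeta=0\quad\forall\,\zeta\in\SS .
\end{equation}

\smallskip
We measure functions with the norms
$$
\|g\|_\gamma:=\|e^{\gamma E}g\|_{L^\infty(\R^6)},
$$
which dominate every $L^p$ norm when $\gamma>0$. Given $T>0$, let $\YY$ be the set of $u\in C([0,T];L^2_{\rm loc})$ such that $\nabla_vu\in L^2_{\rm loc}([0,T]\times\R^6)$ and $\sup_t\|u(t)\|_\gamma<\infty$ for some $\gamma>0$. We call $G$ {\it admissible} if $\sup_t\|G(t)\|_\gamma<\infty$ for some $\gamma>0$ and if $G$ has a positive lower bound on each compact subset of $[0,T]\times\R^6$. A {\it solution} on $[0,T]$ is an admissible $F\in\YY$ which satisfies \eqref{eq:VPL} in the sense of distributions. It is {\it global} if it is a solution for every $T$. To avoid vacuum we assume
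\begin{equation}\label{eq:lower}
F_0\ge c\,e^{-\Gamma E}\quad\text{for some }c,\Gamma>0 .
\end{equation}
Neither the smallness threshold nor the decay estimates below depend on $c$ or $\Gamma$.

\begin{theo}\label{th:local}
Let $\gamma\in(0,1)$ and $N>0$. There exists $\tau>0$ such that any $F_0$ satisfying \eqref{eq:lower} and $\|F_0\|_\gamma\le N$ gives rise to a solution on $[0,\tau]$. Moreover, $F(\tau)$ satisfies a bound of the form \eqref{eq:lower}.
\end{theo}

The main result is the following one.

\begin{theo}\label{th:main}
Assume \eqref{eq:H1}, and \eqref{eq:H2} if $\ee>0$. For any $\beta\in(1/\kappa,1)$ there exists $\eps_0>0$ with the following property. If $F_0$ satisfies \eqref{eq:constraints}, \eqref{eq:lower} and $\|F_0-M\|_\beta\le\eps_0$, then \eqref{eq:VPL} has a global solution. Furthermore, every solution with datum $F_0$ satisfies
\begin{equation}\label{eq:main}
\|F(t)-M\|_\gamma\le C\,(1+t)^{-r}\,\|F_0-M\|_\beta
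\end{equation}
whenever $0<\gamma<\beta$ and $0\le r<\kappa(\beta-\gamma)$, with $C$ independent of $F$ and $t$.
\end{theo}

In particular $\|F(t)-M\|_{L^p}\le t^{-\kappa\beta+o(1)}$ for all $p\in[1,\infty]$. This exponent cannot be improved.

\begin{theo}\label{th:optimal}
Suppose in addition that $V$ is invariant under the rotations around $e_3$, and that outside a ball it is the sum of a constant and of a function $V_0$ homogeneous of degree $\alpha$. Let $\bB=Be_3$, with either $B=0$, or $B>0$ and $\alpha=2$. Among the data of Theorem~\ref{th:main} there are some with $\inf e^{\beta E}F_0>0$. For each of them, every global solution satisfies
$$
\lim_{t\to\infty}\frac{\log\|F(t)-M\|_{L^1}}{\log t}=-\kappa\beta .
$$
\end{theo}

In the two cases of most interest, the normalization \eqref{eq:constraints} can be removed.

\begin{cor}\label{cor:open}
Let $\ee>0$, $\beta\in(1/\kappa,1)$ and $0<r<\kappa\beta$. Assume either
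\begin{itemize}
\item[(a)] \eqref{eq:H1}, \eqref{eq:H2} and $\SS=\R$, or
\item[(b)] \eqref{eq:Penning} with $\omega_\perp^2+B^2/4\ne\omega_3^2$.
\end{itemize}
If $F_0$ satisfies \eqref{eq:lower} and $\|F_0-M\|_\beta$ is small enough, then there is a global solution, and every solution satisfies
$$
\|F(t,\cdot+Z(t))-M_\infty\|_{L^1}\le C(1+t)^{-r}\|F_0-M\|_\beta .
$$
Here $M_\infty$ is a thermal equilibrium with mass and temperature close to those of $M$. In case {\rm(a)}, $Z=0$. In case {\rm(b)}, $M_\infty$ rotates rigidly and $Z(t)\in\R^6$ is the centre of mass of $F(t)$.
\end{cor}

The next remarks compare these statements with earlier work.

\begin{rem}
Relaxation to \eqref{eq:M} is the basis of the physical theory of trapped non-neutral plasmas, reviewed by Dubin and O'Neil \cite{DO}. The stability theorems for the Vlasov-Poisson-Landau system by Guo \cite{Guo12} in the torus, Strain and Zhu \cite{SZ} in $\R^3$, and Dong, Guo and Ouyang \cite{DGO} in a domain concern equilibria of constant density. In a trap the density, and with it the collision frequency, decays like $e^{-V}$. We know of no earlier proof of asymptotic stability in this setting when $\ee>0$. The difficulty is absent when the collisions are with a fixed heat bath, as in the work of H\'erau and Thomann \cite{HT}.
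\end{rem}

\begin{rem}
The closest nonlinear result is due to Cao, He and Ji \cite{CHJ}. They prove stability, with optimal rate, of the time-periodic Maxwellians of the Landau equation in a harmonic potential, without self-consistent or magnetic field. For radial anharmonic potentials, He, Ji and Li \cite{HJL} obtain decay for the {\it linearized} Boltzmann equation, with a rate depending on the growth of $V$ and on the gap between two weights. Theorem~\ref{th:main} thus appears to be new even when $\ee=0$ and $\bB=0$. Some restriction like \eqref{eq:constraints} is natural in general: as observed in \cite{HJL}, subquadratic radial traps have no rotating equilibrium.
\end{rem}

\begin{rem}
Exponential convergence holds for linear models whose collision operator does not depend on $x$. This is proved by Duan and Li \cite{DL} and by Carrapatoso, Dolbeault, H\'erau, Mischler, Mouhot and Schmeiser \cite{CDHMMS}. The latter paper classifies the undamped modes, going back to Boltzmann, which our space $\SS$ accounts for.
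\end{rem}

\begin{rem}
We do not prove uniqueness of the solution, which is why \eqref{eq:main} is established for all solutions. The constants $\eps_0$ and $C$ come from compactness and are not explicit.
\end{rem}

We now outline the proof. The guiding idea is the one of Kavian, Mischler and Ndao \cite{KMN} for the Fokker-Planck equation with subcritical confinement, which extends the factorization method of \cite{GMM} to operators without spectral gap (see also \cite{CM} for the Landau equation in the torus). One writes the generator as $\AA+\BB$. The operator $\BB$ is only weakly dissipative, so that its flow trades weight for time decay. The operator $\AA$ restores the lost weight.

Here the weakness has a mechanical origin. By the virial identity, a particle of large energy $E$ must visit the region $\Phi\le(1/\kappa+o(1))E$, but it need not go deeper. Its mean collision rate can therefore be as low as $e^{-E/\kappa}$. We turn this into an explicit supersolution and obtain, for $f=F-M$,
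\begin{equation}\label{eq:introDuhamel}
\|f(t)\|_\gamma\le\frac{C\|f(0)\|_\beta}{(1+t)^{r}}+C\int_0^t\frac{\|f(s)\|_{\gamma/2}}{(1+t-s)^{r}}\,ds .
\end{equation}
The condition $\kappa\beta>1$ allows $r>1$, which makes the nonlinear terms integrable in time. Gaussian barriers for the Landau equation were used in \cite{CSS}, correctors in $x\cdot v$ for weakly confined kinetic equations in \cite{Cao}, and time dependent weights against an electric field in \cite{DYZ}.

It remains to absorb the integral in \eqref{eq:introDuhamel}. The free energy lives in the small space $L^2(M^{-1}dx\,dv)$, and the mean field obstructs a direct transfer to that space. It creates a source of size $M$ which acts during a time $e^{E/\kappa}$, and $Me^{E/\kappa}$ belongs to the small space only if $\kappa>2$. This fails for the Penning trap. We use the free energy on finite time intervals instead. It shows that $\|f\|_{\gamma/2}$ is small compared with $\|f\|_\gamma$ {\it in quadratic mean over long windows}. Since such means commute with convolution in time, this closes \eqref{eq:introDuhamel} with no loss in the exponent.

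\smallskip
Section~\ref{sec:B} contains the splitting and the estimates on $\BB$. Section~\ref{sec:local} proves Theorem~\ref{th:local} and the conservation laws. The estimate over windows is obtained in Section~\ref{sec:linear}. Theorem~\ref{th:main} and Corollary~\ref{cor:open} are proved in Section~\ref{sec:nonlinear}, and Theorem~\ref{th:optimal} in Section~\ref{sec:optimal}.

\section{The splitting $\LL=\AA+\BB$ and decay estimates for $\BB$}\label{sec:B}

By \eqref{eq:H1} we have $V\ge c|x|^{\alpha/2}$, so that $|x|$ is bounded by a power of $E$. The density of $M$ decays faster than any power of $|x|$. Hence $U_M\in C^2$, the function $x\cdot\nabla U_M$ is bounded, and $U_M$ is comparable with $\ee\langle x\rangle^{-1}$. We set $\rho:=e^{-\Phi}$. For any $\gamma>0$, direct estimates of the convolutions give
\begin{equation}\label{eq:coef}
\langle v\rangle|\ba_g|+|\bb_g|+|U_g|+|\nabla U_g|\le C_\gamma\|g\|_\gamma .
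\end{equation}
We also have
\begin{equation}\label{eq:coefM}
c\rho\le\langle v\rangle\tr\ba_M\le C\rho,\qquad\bb_M=-\ba_Mv,\qquad\ba_Mv\cdot v=\tr\ba_M-8\pi M,
\end{equation}
where the last identity expresses $Q(M,M)=0$.

Define
$$
\TT:=v\cdot\nabla_x+(v\wedge\bB-\nabla\Phi)\cdot\nabla_v,\qquad
\PP_G:=\partial_t+\TT-\nabla U_{G-M}\cdot\nabla_v-Q(G,\cdot),
$$
and note that $\TT E=0$. Equation \eqref{eq:VPL} reads $\PP_FF=0$. For $f:=F-M$, it becomes
\begin{equation}\label{eq:f}
\PP_Ff=\AA_0f,\qquad\AA_0f:=Q(f,M)-v\cdot\nabla U_f\,M .
\end{equation}
The linearized equation $\partial_tf=\LL f$ is $\PP_Mf=\AA_0f$. With $q:=K{\bf 1}_{E\le R}$, for constants $K,R$ to be chosen, we split $\LL$ into
$$
\AA:=\AA_0+q,\qquad\BB:=-\TT+Q(M,\cdot)-q .
$$
By \eqref{eq:coef}, for any $\gamma>0$,
\begin{equation}\label{eq:A}
|\AA_0g|+|\AA g|\le C\,\|g\|_\gamma\,E\,M .
\end{equation}

\subsection{The equation with frozen coefficients}
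Let $G$ be admissible and $b=b(t)>0$. Then
\begin{equation}\label{eq:expo}
e^{bE}\,\PP_G\,e^{-bE}=-b'E+b\,v\cdot\nabla U_{G-M}+b\tr\ba_G-b^2\,\ba_Gv\cdot v-8\pi G .
\end{equation}
Since $\ba_G\ge0$, we deduce
\begin{equation}\label{eq:crude}
-b'E-C_G(1+b\sqrt E)\le e^{bE}\,\PP_G\,e^{-bE}\le-b'E+C_G\,b\sqrt E,
\end{equation}
where the lower bound is for $b\le1$. The constant $C_G$ depends only on $\gamma$ and on a bound for $\sup_t\|G\|_\gamma$. Throughout, $\chi_n:=\chi(E/n)$, where $\chi\ge0$ is a smooth cutoff equal to $1$ near the origin.

\begin{lem}\label{lem:frozen}
Let $G$ be admissible and let $q\ge0$ be bounded.

{\bf (a)} If $u\in\YY$, $u(0)\le0$ and $(\PP_G+q)u$ is a locally bounded nonpositive function, then $u\le0$.

{\bf (b)} If $\|u_0\|_\gamma<\infty$ for some $\gamma\in(0,1)$, there is $u\in\YY$ with $(\PP_G+q)u=0$ and $u(0)=u_0$.

{\bf (c)} Let $G_n$ be admissible, with a common upper bound and, on each compact set, a common positive lower bound for large $n$. Let $u_n\in\YY$ be such that $\sup_t\|u_n\|_\gamma$ and $\|\PP_{G_n}u_n\|_{L^\infty}$ are bounded. Then, along a subsequence, $\nabla_vu_n$ converges weakly in $L^2_{\rm loc}([0,T]\times\R^6)$, and $u_n$ converges in the norm $\sup_{[\tau,T]}\|\cdot\|_{\gamma/2}$ for every $\tau>0$.
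\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:frozen}]
{\bf Step 1.} Suppose that $u$ is bounded and that $\nabla_vu$ and $\PP_Gu$ are in $L^2_{\rm loc}$. Then $(\partial_t+v\cdot\nabla_x)u$ is locally in $L^2_{t,x}H^{-1}_v$. Mollifying at scale $\eps$ in $x$ and $\eps^2$ in $v$ produces a commutator of size $O(\eps)$. It follows as usual that $u\in C([0,T];L^2_{\rm loc})$ and that, for $j\in C^2(\R)$,
\begin{equation}\label{eq:chain}
\PP_G\,j(u)=j'(u)\PP_Gu-j''(u)\,\ba_G\nabla_vu\cdot\nabla_vu+8\pi G\,(uj'(u)-j(u)).
\end{equation}
With $j(u)=u^2$ and a cutoff, we get the local energy estimate. It bounds $\nabla_vu$ in $L^2_{\rm loc}$ in terms of local bounds for $u$, $\PP_Gu$, the coefficients and $\ba_G^{-1}$.

In case (a), a convex approximation of $u_+$ in \eqref{eq:chain} gives $\PP_Gu_+\le0$. Testing against $\chi_n$, we find
$$
\iint u_+(t)\chi_n\le\int_0^t\!\!\iint u_+\bigl(\ba_G:\nabla_v^2\chi_n+(2\bb_G-\nabla U_{G-M})\cdot\nabla_v\chi_n\bigr).
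$$
The right-hand side tends to $0$, and thus $u_+=0$.

\smallskip\noindent
{\bf Step 2.} Let $C=C_G+1$ and $\bar u:=\|u_0\|_\gamma\exp(Ct-\gamma e^{-Ct}E)$. By \eqref{eq:crude}, $\PP_G\bar u\ge\bar u$. Choose $\eps_n\in(0,1/n)$ such that $\eps_n|\Delta_x\bar u|\le\bar u$ in the ball of radius $n$ of $\R^6$. In that ball, solve the uniformly parabolic equation $(\PP_G+q-\eps_n\Delta_x)u_n=0$ with datum $u_0$ and zero boundary values. The maximum principle gives $|u_n|\le\bar u$, and the local energy estimate is uniform in $n$. Any weak limit has the properties stated in (b).

\smallskip\noindent
{\bf Step 3.} We use the following theorem of Golse, Imbert, Mouhot and Vasseur \cite{GIMV}. Consider a weak solution of
$$
\partial_tu+v\cdot\nabla_xu={\rm div}_v(A\nabla_vu)+D\cdot\nabla_vu+s
$$
in a backward kinetic cylinder, where $A,D,s$ are bounded and measurable and $A$ is uniformly elliptic. Then $u$ is H\"older continuous in any smaller cylinder with the same top point, with norm at most $C(\|u\|_{L^2}+\|s\|_{L^\infty})$. The constant and the exponent depend only on the cylinders and on the bounds for $A,A^{-1},D$.

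The $u_n$ in (c) are therefore equicontinuous on compact subsets of $(0,T]\times\R^6$. We conclude with the Arzel\`a-Ascoli theorem, the bound on $\|u_n\|_\gamma$ and the local energy estimate.
\end{proof}

\subsection{Weak dissipativity}
Given $\beta$ as in Theorem~\ref{th:main}, we fix $r_0>1$ and $\gamma_0>0$ with $r_0<\kappa(\beta-2\gamma_0)$. The next lemma covers the flow of $\BB$, which is the case $G=M$, together with its nonlinear perturbations.

\begin{lem}\label{lem:B}
Let $0<\gamma<\gamma_1<1$ and $0\le r<\kappa(\gamma_1-\gamma)$. There exist $K,R,C$, independent of $T$, with the following property. If $G$ is admissible with
\begin{equation}\label{eq:boot}
\|G(t)-M\|_{\gamma_0}\le(1+t)^{-r_0}\quad\text{on }[0,T],
\end{equation}
and if $u\in\YY$ solves $(\PP_G+q)u=S$ with $\sup_t\|S\|_{\gamma_1}<\infty$, then
$$
\|u(t)\|_\gamma\le\frac{C\|u(0)\|_{\gamma_1}}{(1+t)^r}+C\int_0^t\frac{\|S(s)\|_{\gamma_1}}{(1+t-s)^r}\,ds .
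$$
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:B}]
Choose $1/\kappa<\sigma_1<\sigma<1$ such that $\delta:=\gamma_1-\gamma-r\sigma>0$.

\smallskip\noindent
{\bf Step 1.} By \eqref{eq:H1},
$$
\TT(x\cdot v)=|v|^2+v\cdot(\bB\wedge x)-x\cdot\nabla\Phi\le CE\quad\text{on }\R^6 .
$$
If $\Phi\ge\sigma_1E$, then $|v|^2\le2\xi_1^2\Phi$ with $\xi_1:=(1/\sigma_1-1)^{1/2}<\xi$. In that region and for large $E$, \eqref{eq:kappa} gives
\begin{equation}\label{eq:virial}
\TT(x\cdot v)\le(2\xi_1^2+2\lambda\xi_1-\alpha+o(1))\,\Phi\le-cE .
\end{equation}

\noindent
{\bf Step 2.} We define $m:=e^{-w}(1-k)$, where
\begin{gather*}
w(t,E):=\bigl(\gamma_1-\delta+\delta(1+t)^{1-r_0}\bigr)E+r\log(1+te^{-\sigma E}),\\
k:=c_0\,e^{-\sigma E}\,x\cdot v,
\end{gather*}
and $c_0>0$ is so small that $|k|\le1/2$. Denoting by primes the derivatives in $E$, we have
$$
\gamma\le w'\le\gamma_1,\qquad0\le w''\le r,\qquad|\nabla_vk|+|\nabla_v^2k|\le Ce^{-\sigma E/2}.
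$$
Since $1+te^{-\sigma E}\ge(1+t)e^{-\sigma E}$, we also have
\begin{equation}\label{eq:m}
m(0)\ge\tfrac12e^{-\gamma_1E},\qquad m(t)\le\tfrac32(1+t)^{-r}e^{-\gamma E}.
\end{equation}

By \eqref{eq:coefM},
\begin{align*}
e^wQ(M,e^{-w})&=(w'^2-w'')\,\ba_Mv\cdot v-w'\tr\ba_M+8\pi M\\
&\le-\gamma(1-\gamma_1)\tr\ba_M+8\pi M .
\end{align*}
The terms of $Q(M,m)$ in which $k$ is differentiated are $O(\rho e^{-\sigma E/2}m)$. Hence, for large $E$,
$$
-Q(M,m)\ge(c\rho E^{-1/2}-Ce^{-E})\,m .
$$
On the other hand, $\TT m=-c_0e^{-w-\sigma E}\,\TT(x\cdot v)$. Where $\Phi\ge\sigma_1E$, \eqref{eq:virial} gives $\TT m\ge cEe^{-\sigma E}m$. Where $\Phi\le\sigma_1E$, we only have $\TT m\ge-CEe^{-\sigma E}m$, but there $\rho\ge e^{-\sigma_1E}$ and the collision term dominates. In both regions, for large $E$ and uniformly in time,
\begin{equation}\label{eq:m1}
\TT m-Q(M,m)\ge cEe^{-\sigma E}m .
\end{equation}
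Next,
\begin{equation}\label{eq:m2}
\partial_tm\ge\bigl(\delta(r_0-1)(1+t)^{-r_0}E-re^{-\sigma E}\bigr)m .
\end{equation}
Finally $|\nabla_v^im|\le C\langle v\rangle^im$ for $i=1,2$. Thus \eqref{eq:coef} and \eqref{eq:boot} give
\begin{equation}\label{eq:m3}
|(\PP_G-\PP_M)m|\le C(1+t)^{-r_0}\sqrt E\;m .
\end{equation}
By \eqref{eq:m1}--\eqref{eq:m3}, there is $R$ such that $\PP_Gm\ge0$ on $\{E>R\}$. On $\{E\le R\}$, the quotient $\PP_Gm/m$ is bounded by some constant $K$. With these choices, $(\PP_G+q)m\ge0$ everywhere.

\smallskip\noindent
{\bf Step 3.} For $s\ge0$, the function $G(s+\cdot)$ also satisfies \eqref{eq:boot}. Hence $m(t-s)$ is a supersolution for $t\ge s$. By \eqref{eq:m},
$$
\bar u(t):=2\|u(0)\|_{\gamma_1}m(t)+2\int_0^t\|S(s)\|_{\gamma_1}\,m(t-s)\,ds
$$
satisfies $(\PP_G+q)\bar u\ge|S|$ and $\bar u(0)\ge|u(0)|$. Lemma~\ref{lem:frozen}(a) gives $|u|\le\bar u$, and we conclude with \eqref{eq:m}.
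\end{proof}

\section{Local existence and conservation laws}\label{sec:local}

\begin{proof}[Proof of Theorem~\ref{th:local}]
Let $C_1$ be twice the constant in \eqref{eq:crude} for functions $0\le G\le Ne^{-\gamma E/2}$, and set $\tau:=\gamma/(2C_1)$. For any such admissible $G$, the functions
$$
\underline F:=c\exp(-\Gamma e^{C_1t}E),\qquad\overline F:=Ne^{-(\gamma-C_1t)E}
$$
satisfy $\PP_G\underline F\le0\le\PP_G\overline F$ on $[0,\tau]$, because $E\ge1$.

Using Lemma~\ref{lem:frozen}(b) on successive intervals of length $1/n$, we solve
$$
\PP_{G_n}F_n=0,\qquad F_n(0)=F_0,\qquad G_n(t):=F_n\bigl((t-1/n)_+\bigr).
$$
At each step, Lemma~\ref{lem:frozen}(a) gives $\underline F\le F_n\le\overline F\le Ne^{-\gamma E/2}$, so the construction reaches the time $\tau$. By Lemma~\ref{lem:frozen}(c), along a subsequence, $F_n$ and $G_n$ converge to the same continuous function $F$ for $t>0$, and $\nabla_vF_n$ converges weakly. By \eqref{eq:coef} we may pass to the limit in the weak formulation. The limit is a solution and $F\ge\underline F$.
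\end{proof}

\begin{lem}\label{lem:cons}
If $F=M+f$ is a solution whose datum satisfies \eqref{eq:constraints}, then at all times
\begin{equation}\label{eq:cons}
\iint f\zeta=0\quad\forall\,\zeta\in\SS,\qquad\iint fE=-\frac12\iint f\,U_f .
\end{equation}
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:cons}]
We test the equation against $\zeta\chi_n$ and let $n\to\infty$, using the exponential decay of $F$. The operator $Q(F,F)$ conserves mass, momentum and kinetic energy at each $x$. If $\ee>0$, then $\zeta=p+u\cdot v$ with $(u(x)-u(y))\cdot(x-y)=0$, so that $\iint F\,u\cdot\nabla U_F=0$ by symmetry. In all cases,
$$
\frac d{dt}\iint F\zeta=\iint F\,\TT_0\zeta,\qquad\zeta\in\SS .
$$
The same holds for $M$. The moments of $f$ against $\SS$ thus solve a finite linear differential system with zero datum, and they vanish.

Likewise $\frac d{dt}\iint F(\frac12|v|^2+V)=-\iint F\,v\cdot\nabla U_F$. By the continuity equation, this equals $-\frac12\frac d{dt}\iint FU_F$. Hence $\EE(F)=\EE(M)$, which is the second identity.
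\end{proof}

\section{The linearized equation}\label{sec:linear}

We fix $\gamma\in(0,1)$. In this section, a {\it linear solution} is a function $f\in\YY$ with $\sup_t\|f\|_\gamma<\infty$, $\PP_Mf=\AA_0f$, and
\begin{equation}\label{eq:lincons}
\iint f(t)\,\zeta=0\qquad\forall\,\zeta\in\SS+\R E,\quad\forall\,t .
\end{equation}
Let $\mu:=e^{-|v|^2/2}$. For each $x$, we denote by $\Pi g$ the element of ${\rm span}(\mu,v_i\mu,|v|^2\mu)$ which has the same moments as $g$ against $1,v,|v|^2$. Clearly $\|g-\Pi g\|_{L^2}\le C\|g\|_{\gamma/2}$.

\subsection{Macroscopic solutions}
The compactness scheme of the next lemma comes from Guo \cite{GuoVPB}; see \cite{Kim} for a version with a periodic potential. The identification of the powers of $v$ is classical, see \cite{CDHMMS}.

\begin{lem}\label{lem:obs}
For any $\eta>0$ there is $C_\eta$ such that any linear solution on $[0,2]$ satisfies
$$
\sup_{[1,2]}\|f\|_{\gamma/2}\le\eta\sup_{[0,2]}\|f\|_\gamma+C_\eta\|f-\Pi f\|_{L^2([0,2]\times\R^6)} .
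$$
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:obs}]
{\bf Step 1.} Otherwise there are linear solutions with $\sup_{[0,2]}\|f_n\|_\gamma=1$, $\sup_{[1,2]}\|f_n\|_{\gamma/2}\ge\eta$ and $f_n-\Pi f_n\to0$ in $L^2$. By \eqref{eq:A} and Lemma~\ref{lem:frozen}(c), a subsequence converges to a linear solution $f\ne0$ with $f=\Pi f$. Then $Q(M,f)+Q(f,M)=0$, so that
\begin{equation}\label{eq:free}
\partial_tf+\TT f+v\cdot\nabla U_f\,M=0 .
\end{equation}
We show that $f=0$. After a mollification, we may assume that $f$ is smooth in time.

\smallskip\noindent
{\bf Step 2.} Write $f/M+U_f=p+u\cdot v+cE$, with $p,u,c$ functions of $(t,x)$. Equation \eqref{eq:free} becomes
$$
(\partial_t+\TT)(p+u\cdot v+cE)=\partial_tU_f .
$$
The terms of degree $3$ in $v$ give $c=c(t)$. Those of degree $2$ say that the symmetric gradient of $u$ is $-\frac12c'I$. Hence $u+\frac12c'x$ is a rigid motion. The terms of degree $1$ and $0$ give
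\begin{equation}\label{eq:macro}
\partial_tu+\nabla p+\bB\wedge u=0,\qquad\partial_tp+c'\Phi-u\cdot\nabla\Phi=\partial_tU_f .
\end{equation}
In particular $p$ is a polynomial of degree $\le2$ in $x$.

\smallskip\noindent
{\bf Step 3.} We claim that $c'=0$ if $\ee>0$. Let $n:=\int M\,dv$. The current of $f$ is $nu$, so the continuity equation yields
$$
\partial_tU_f+u\cdot\nabla U_M=-\frac\ee{4\pi}\int\frac{(u(x)-u(y))\cdot(x-y)}{|x-y|^3}\,n(y)\,dy=\frac{c'}2\,U_M .
$$
The second equation in \eqref{eq:macro} becomes
\begin{equation}\label{eq:macro2}
\partial_tp-u\cdot\nabla V+c'\,(V+\tfrac12U_M)=0 .
\end{equation}
Suppose that $c'\ne0$ at some time, and set $Y:=-2u/c'$ at that time. Then $Y\cdot\nabla V+2V=P-U_M$ for a polynomial $P$ of degree $\le2$. The flow of $Y$ is $\varphi_s(x)=x_0+e^sR_s(x-x_0)$, for some point $x_0$ and some rotations $R_s$. Integrating along it, we get
$$
V=\int_{-\infty}^0e^{2s}\,P\circ\varphi_s\,ds-\int_{-\infty}^0e^{2s}\,U_M\circ\varphi_s\,ds .
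$$
The first integral is a polynomial of degree $\le2$. The second is comparable with $\int_{-\infty}^0e^{2s}(1+e^s|x-x_0|)^{-1}ds$, hence with $\langle x\rangle^{-1}$. This contradicts \eqref{eq:H2}.

\smallskip\noindent
{\bf Step 4.} Set $\zeta:=p+u\cdot v$ if $\ee>0$, and $\zeta:=p+u\cdot v+cE$ if $\ee=0$. By Steps 2 and 3, $\zeta(t)\in\WW$ and $\partial_t\zeta+\TT_0\zeta=0$. The span of the functions $\zeta(t)$ is thus invariant under $\TT_0$, and so $\zeta(t)\in\SS$. Now \eqref{eq:lincons} gives
$$
\iint f^2/M+\iint f\,U_f=0 .
$$
Both terms are nonnegative, so $f=0$.
\end{proof}

\subsection{Dissipation in a large space}
We recall the coercivity estimate of Degond and Lemou \cite{DeL} and Guo \cite{Guo02}. If $g=\mu h$ is a function of $v$ with $\int\mu h^2\,dv<\infty$, then
\begin{equation}\label{eq:gap}
\int\mu\,\ba_\mu\nabla h\cdot\nabla h\,dv-\int Q(g,\mu)\,h\,dv\ge c\int\frac{|g-\Pi g|^2}{\langle v\rangle\,\mu}\,dv,
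\end{equation}
provided the left-hand side is finite. That side is unchanged when $(\mu,h)$ is replaced by $(M,g/M)$. A linear solution may have infinite free energy, and we use the splitting to get around this.

\begin{lem}\label{lem:diss}
There is $C$, independent of $T$, such that any linear solution on $[0,T]$ satisfies
$$
\int_0^T\|f-\Pi f\|_{L^2}^2\,dt\le C\int_0^T(\|f\|_\gamma+z)\,z\,dt,\qquad z(t):=\frac{\|f(0)\|_\gamma}{(1+t)^{\gamma/2}} .
$$
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:diss}]
{\bf Step 1.} We choose $q$ by applying Lemma~\ref{lem:B} with $(\gamma,\gamma/2,\gamma/2)$ in place of $(\gamma_1,\gamma,r)$. This is allowed since $\kappa>1$. Let $f_2\in\YY$ solve $\partial_tf_2=\BB f_2$ with $f_2(0)=f(0)$. Then $\|f_2\|_{\gamma/2}\le Cz$. The difference $f_1:=f-f_2$ satisfies
\begin{equation}\label{eq:f1}
\partial_tf_1=\BB f_1+\AA f=\LL f_1+\AA f_2,\qquad f_1(0)=0 .
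\end{equation}
By \eqref{eq:expo} and \eqref{eq:coefM}, $\PP_Me^{-3E/4}\ge-Ce^{-3E/4}$. The first form of \eqref{eq:f1}, \eqref{eq:A} and Lemma~\ref{lem:frozen}(a) then show that $\sup_{[0,T]}\|f_1\|_{3/4}<\infty$. We need no uniformity in $T$ here.

\smallskip\noindent
{\bf Step 2.} Let $h:=f_1/M$, so that $Q(M,f_1)={\rm div}_v(M\ba_M\nabla_vh)$. We multiply the second form of \eqref{eq:f1} by $h\chi_n^2$ and let $n\to\infty$. The cutoff error $\iint Mh^2\,\ba_M\nabla_v\chi_n\cdot\nabla_v\chi_n$ tends to $0$ by Step 1. Fatou's lemma and \eqref{eq:gap} give
$$
\frac12\iint\frac{f_1(T)^2}M+c\int_0^T\|f_1-\Pi f_1\|_{L^2}^2\le\int_0^T\!\!\iint\bigl(h\,\AA f_2-f_1\,v\cdot\nabla U_{f_1}\bigr).
$$
Integrating \eqref{eq:f1} in $v$, we also obtain
$$
\frac12\iint(f_1U_{f_1})(T)=\int_0^T\!\!\iint\bigl(U_{f_1}\AA f_2+f_1\,v\cdot\nabla U_{f_1}\bigr).
$$
We add the two relations. The factor $M$ in \eqref{eq:A} cancels the factor $M^{-1}$ in $h$, and therefore
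$$
\int_0^T\|f_1-\Pi f_1\|_{L^2}^2\,dt\le C\int_0^T\|f_1\|_{\gamma/2}\,\|f_2\|_{\gamma/2}\,dt .
$$
The lemma follows, since $\|f_1\|_{\gamma/2}\le\|f\|_\gamma+Cz$ and $\|f_2-\Pi f_2\|_{L^2}\le Cz$.
\end{proof}

For an integer $L\ge1$, and with $f(s):=0$ for $s<0$, we introduce the window norm
$$
N_{\gamma,L}[f](t):=\Bigl(\sum_{j=0}^{L-1}\ \sup_{s\in[t-j-1,t-j]}\|f(s)\|_\gamma^2\Bigr)^{1/2}.
$$

\begin{prop}\label{prop:window}
For any $\eta>0$ there is $L$ such that any linear solution on $[0,2L]$ satisfies
$$
N_{\gamma/2,L}[f](2L)\le\eta\,N_{\gamma,2L}[f](2L).
$$
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:window}]
Normalize $N_{\gamma,2L}[f](2L)=1$, so that $\int_0^{2L}\|f\|_\gamma^2\,dt\le1$. There is $t_1\in[0,L-1]$ with $\|f(t_1)\|_\gamma^2\le1/L$. We apply Lemma~\ref{lem:diss} from the time $t_1$. Since $\int z^2\,dt\le CL^{-\gamma}$, we get
$$
\int_{L-1}^{2L}\|f-\Pi f\|_{L^2}^2\,dt\le CL^{-\gamma/2}.
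$$
We now apply Lemma~\ref{lem:obs}, with $\eta/4$, on the intervals $[j-2,j]$ for $L<j\le2L$. Summing the squares gives
$$
N_{\gamma/2,L}[f](2L)^2\le\eta^2/4+C\,C_{\eta/4}^2\,L^{-\gamma/2},
$$
and it suffices to take $L$ large.
\end{proof}

\section{The nonlinear equation - decay estimate}\label{sec:nonlinear}

\subsection{Data with the invariants of $M$}

\begin{prop}\label{prop:apriori}
Let $0<\gamma<\beta$ and $0\le r<\kappa(\beta-\gamma)$. There is $C$, independent of $T$, such that \eqref{eq:main} holds on $[0,T]$ for any solution $F$ which satisfies \eqref{eq:constraints}, and \eqref{eq:boot} with $G=F$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:apriori}]
Write $f:=F-M$ and $\eps:=\|f(0)\|_\beta$. In Steps 1 and 2 we assume $\gamma\le\gamma_0$ and $r>1$.

\smallskip\noindent
{\bf Step 1.} Given $\eta>0$, let $L$ be associated with $\eta/2$ by Proposition~\ref{prop:window}. We claim that there is $t_*\ge2L$, independent of $F$ and $T$, such that
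\begin{equation}\label{eq:window}
N_{\gamma/2,L}[f](t)\le\eta\,N_{\gamma,2L}[f](t)\qquad\text{for }t_*\le t\le T .
\end{equation}
If not, the inequality fails for some solutions $F_n=M+f_n$ at times $t_n\to\infty$. Set $\delta_n:=N_{\gamma,2L}[f_n](t_n)$ and, for $s\in[0,2L]$,
$$
g_n(s):=f_n(t_n-2L+s)/\delta_n,\qquad G_n(s):=F_n(t_n-2L+s).
$$
Then $\|g_n(s)\|_\gamma\le1$ and $\PP_{G_n}g_n=\AA_0g_n$. By \eqref{eq:boot}, $\delta_n\to0$ and $\sup_s\|G_n-M\|_{\gamma_0}\to0$. Lemma~\ref{lem:frozen}(c) provides a limit $g$, which solves $\PP_Mg=\AA_0g$. By \eqref{eq:cons}, $g_n$ is orthogonal to $\SS$ and $\iint g_nE=O(\delta_n)$. Hence $g$ is a linear solution. We have $N_{\gamma,2L}[g](2L)\le1$ by lower semicontinuity, and $N_{\gamma/2,L}[g](2L)\ge\eta$ by strong convergence on $[L,2L]$. This contradicts the choice of $L$.

\smallskip\noindent
{\bf Step 2.} We write \eqref{eq:f} as $(\PP_F+q)f=\AA f$. Lemma~\ref{lem:B} with $\gamma_1=\beta$, together with \eqref{eq:A}, gives \eqref{eq:introDuhamel}. Gronwall's lemma then yields $\|f(t)\|_\gamma\le Ce^{Ct}\eps$. Taking window norms in \eqref{eq:introDuhamel} and using Minkowski's inequality, we get
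\begin{equation}\label{eq:Mink}
N_{\gamma,L}[f](t)\le\frac{C_L\,\eps}{(1+t)^r}+C\int_0^t\frac{N_{\gamma/2,L}[f](t-s)}{(1+s)^r}\,ds,
\end{equation}
where $C$ does not depend on $L$ or $\eta$.

Let $X:=\sup_{[0,T]}(1+t)^rN_{\gamma,L}[f](t)$, which is finite by \eqref{eq:boot}. We have
$$
N_{\gamma,2L}[f](t)\le N_{\gamma,L}[f](t)+N_{\gamma,L}[f](t-L).
$$
Using \eqref{eq:window} for $t\ge t_*$ and the Gronwall bound for $t\le t_*$, we deduce
$$
N_{\gamma/2,L}[f](t)\le\bigl((1+2^r)\,\eta X+C_\eta\,\eps\bigr)(1+t)^{-r}\quad\text{on }[0,T].
$$
Since $r>1$, inserting this into \eqref{eq:Mink} gives $X\le C'_\eta\eps+C'\eta X$, with $C'$ independent of $\eta$. We take $\eta:=1/(2C')$, and \eqref{eq:main} follows because $\|f(t)\|_\gamma\le N_{\gamma,L}[f](t)$.

\smallskip\noindent
{\bf Step 3.} For general $(\gamma,r)$, pick $r'>\max(1,r)$ and $\gamma'\in(0,\gamma_0]$ with $r'<\kappa(\beta-\gamma')$. By Step 2 and \eqref{eq:A}, $\|\AA f(s)\|_\beta\le C\eps(1+s)^{-r'}$. Lemma~\ref{lem:B} for the pair $(\gamma,r)$ then gives \eqref{eq:main}.
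\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $C_0\ge1$ be the constant of Proposition~\ref{prop:apriori} for $(\gamma,r)=(2\gamma_0,r_0)$, and set $\eps_0:=1/(2C_0)$. Consider any solution $F=M+f$ on $[0,T]$. Let $T_*\in[0,T]$ be the largest time up to which $F$ satisfies \eqref{eq:boot}. It exists because $t\mapsto\|f(t)\|_{\gamma_0}$ is lower semicontinuous. The proposition gives
$$
d:=\|f(T_*)\|_{2\gamma_0}\le\tfrac12(1+T_*)^{-r_0}.
$$
Suppose that $T_*<T$. By \eqref{eq:f} and \eqref{eq:A}, $|\PP_Ff|\le Ce^{-2\gamma_0E}$ for some $C$ depending on $F$. Enlarging $C$, we deduce from \eqref{eq:crude} and Lemma~\ref{lem:frozen}(a) that
$$
|f(T_*+s)|\le(d+Cs)\,e^{-(2\gamma_0-Cs)E}
$$
for small $s\ge0$. Then \eqref{eq:boot} holds beyond $T_*$, which is absurd. Hence $T_*=T$, and \eqref{eq:main} follows from Proposition~\ref{prop:apriori}.

In particular $\|F(t)\|_{\gamma_0}\le M_0+1$ for every solution. We can therefore apply Theorem~\ref{th:local} repeatedly with a fixed time step, and this produces a global solution.
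\end{proof}

\subsection{General data}

\begin{proof}[Proof of Corollary~\ref{cor:open}]
We treat case (b). For case (a), omit Step 1, the function $J$ and the parameter $\pi_2$.

\smallskip\noindent
{\bf Step 1.} The elements of $\SS$ are the initial values of the solutions $\zeta=p+u\cdot v\in\WW$ of $\partial_t\zeta+\TT_0\zeta=0$. This class is preserved by passing to a rotating frame. For $\Omega=-B/2$ the magnetic field disappears, and the potential is axisymmetric but not isotropic. In that frame, $\partial_tu+\nabla p=0$ forces the rotational part of $u$ to be constant and $p$ to be affine. Then $\partial_tp=u\cdot\nabla V$ forces that rotation to preserve $V$. Consequently $\SS={\rm span}(1,x_i,v_i,J)$ in every rotating frame.

The external force is linear. Hence, if $Z(t)$ is any trajectory of $\TT_0$, then $F(t,\cdot+Z(t))$ solves \eqref{eq:VPL} whenever $F$ does. The centre of mass is such a trajectory, and its initial value is $O(\|F_0-M\|_\beta)$. After an arbitrarily small decrease of $\beta$, we may thus assume that it vanishes.

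\smallskip\noindent
{\bf Step 2.} For small $\pi\in\R^3$ we look for stationary solutions
$$
M_\pi=M_0\exp\bigl(\pi_0-(1+\pi_1)(\tfrac12|v|^2+V+U)+\pi_2J\bigr),\qquad U=U_{M_\pi}.
$$
We regard this as an equation for $U\in C_b(\R^3)$. Its linearization at $\pi=0$ is $\varphi\mapsto\varphi+U_{\varphi M}$. This is a compact perturbation of the identity. It is injective, as one sees by integrating against $\varphi M$. The implicit function theorem gives a $C^1$ family $M_\pi$, which is even and axisymmetric by local uniqueness. Since $|J|\le CE$, we have $\|M_\pi-M\|_\beta=O(|\pi|)$.

The map $\pi\mapsto(\iint M_\pi,\EE(M_\pi),\iint M_\pi J)$ has an invertible differential at $0$. Indeed, a tangent vector $\dot M$ satisfies
$$
\dot M/M+U_{\dot M}=\dot\pi_0-\dot\pi_1E+\dot\pi_2J .
$$
If $\dot M$ is orthogonal to $1,E,J$, then $\iint\dot M^2/M+\iint\dot MU_{\dot M}=0$, whence $\dot M=0$ and $\dot\pi=0$. We can thus choose $\pi=O(\|F_0-M\|_\beta)$ such that $M_\infty:=M_\pi$ has the same invariants as $F_0$.

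\smallskip\noindent
{\bf Step 3.} We pass to the frame $\Omega=\pi_2/(1+\pi_1)$ and scale the temperature to $1$. Then $M_\pi$ takes the form \eqref{eq:M}, and \eqref{eq:constraints} holds. The new energy function is $(1+O(\pi))E+O(1)$, and the new value of $\kappa$ tends to the old one as $\pi\to0$.

After another small decrease of $\beta$, it remains to check that the constants of Theorem~\ref{th:main}, for a fixed pair $(\gamma,r)$, are uniform for small $\pi$. The explicit estimates of Sections~\ref{sec:B} and \ref{sec:local} are uniform. In Step 1 of Proposition~\ref{prop:apriori}, we let $\pi_n\to0$ along the contradicting sequence. The limit is still a linear solution for $\pi=0$, because the generators of $\SS$ depend continuously on $\pi$. So \eqref{eq:window} holds for all small $\pi$, with the same $L$ and $t_*$. It is used for finitely many values of $(\gamma,\eta)$ only, and the rest of the proof is unchanged.
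\end{proof}

\section{Optimality of the rate}\label{sec:optimal}

\begin{proof}[Proof of Theorem~\ref{th:optimal}]
The upper bound is contained in Theorem~\ref{th:main}. For the lower bound, we follow the mass located near the circular orbits of large energy.

\smallskip\noindent
{\bf Step 1.} Let $\varphi_i\in C_c(\R^6)$ be dual to a basis of $\SS+\R E$, and set
$$
F_0:=M+\delta e^{-\beta E}+\sum s_i\varphi_i .
$$
For small $\delta>0$, the implicit function theorem gives $s_i=O(\delta)$ such that \eqref{eq:constraints} holds. Then $F_0\ge\delta e^{-\beta E}$ and $\|F_0-M\|_\beta=O(\delta)$. So data with the required properties exist.

\smallskip\noindent
{\bf Step 2.} If $M'$ is obtained from $M$ by a rotation around $e_3$, then $(M-M')(U_M-U_{M'})\le0$ by \eqref{eq:M}. The integral of this function is nonnegative, so $M'=M$. Thus $\Phi$ is axisymmetric and $\TT J=0$.

Let $E_0:=\frac12|v|^2+V_0$, so that $E-E_0$ is bounded. Let $J_*$ be the maximum of $J$ on $\{E_0=1\}$. We claim that $V_0=1/\kappa$ at every maximizer. The largest distance to the axis on $\{V_0=s\}$ has the form $\varrho=\varrho_*s^{1/\alpha}$, and $B\varrho=\lambda\sqrt{2s}$. Hence $J_*$ is the maximum over $s\in[0,1]$ of
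$$
\varrho\sqrt{2(1-s)}+\tfrac12B\varrho^2 .
$$
It is not attained at the endpoints. At a critical point,
$$
2(1-s)+2\lambda\sqrt{s(1-s)}=\alpha s .
$$
By \eqref{eq:kappa} this means $(1-s)/s=\xi^2$, which proves the claim.

\smallskip\noindent
{\bf Step 3.} Fix $\sigma\in(0,1/\kappa)$ and $\beta_1\in(\beta,1)$. Take $\Theta\in C_c^\infty(\R^2;[0,1])$ equal to $1$ near $(1,J_*)$. For large $\Lambda$, set
$$
\theta:=\Theta\bigl(E/\Lambda,\ J/\Lambda^{1/2+1/\alpha}\bigr),\qquad I(t):=\iint F(t)\,\theta^\Lambda .
$$
The dilation $(x,v)\mapsto(\Lambda^{1/\alpha}x,\Lambda^{1/2}v)$ multiplies $E_0$ by $\Lambda$ and $J$ by $\Lambda^{1/2+1/\alpha}$. By Step 2, if the support of $\Theta$ is small enough, then on the support of $\theta$
$$
\Phi\ge\sigma\Lambda,\qquad\beta_1\Lambda\le E\le2\Lambda,\qquad|\nabla_v\theta|+|\nabla_v^2\theta|\le C\Lambda^{-1/2}.
$$
Moreover $\theta=1$ on the dilate of any small neighbourhood of a maximizer. Since $\inf e^{\beta E}F_0>0$, we get $I(0)^{1/\Lambda}\ge e^{-\beta}-o(1)$ as $\Lambda\to\infty$.

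We have $\TT\theta=0$. Dropping the nonnegative term which contains $\ba_F\nabla_v\theta\cdot\nabla_v\theta$, we find
$$
I'\ge\Lambda\iint F\,\theta^{\Lambda-1}\bigl(\ba_F:\nabla_v^2\theta+(2\bb_F-\nabla U_{F-M})\cdot\nabla_v\theta\bigr).
$$
By \eqref{eq:coef}, \eqref{eq:coefM} and \eqref{eq:main}, the three coefficients are $O(e^{-\sigma\Lambda}+(1+t)^{-r_0})$ on the support of $\theta$. H\"older's inequality gives $\iint F\theta^{\Lambda-1}\le CI^{1-1/\Lambda}$. Therefore
$$
\frac d{dt}\,I^{1/\Lambda}\ge-C\Lambda^{-1/2}\bigl(e^{-\sigma\Lambda}+(1+t)^{-r_0}\bigr).
$$
At the time $t=e^{\sigma\Lambda}$, we obtain $I(t)\ge e^{-(\beta+o(1))\Lambda}$. On the other hand, $\iint M\theta^\Lambda\le e^{-(\beta_1+o(1))\Lambda}$. It follows that
$$
\|F(t)-M\|_{L^1}\ge t^{-\beta/\sigma-o(1)}\quad\text{as }t\to\infty,
$$
and we conclude by letting $\sigma\to1/\kappa$.
\end{proof}

\end{document}
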